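# The sharp Yamada–Watanabe criterion for the stochastic heat equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\omega$ be a concave modulus of continuity. We prove that the stochastic heat equation with space-time white noise is pathwise unique for every noise coefficient with modulus $\omega$ if and only if $\int_0^1h^2\omega(h)^{-4}dh=\infty$. When the integral converges, the counterexample can be chosen with $1\le\sigma\le2$. Thus nondegeneracy of the noise does not lower the Hölder threshold $3/4$, and $h^{3/4}(\log 1/h)^q$ guarantees uniqueness exactly when $q\le1/4$. Both proofs treat the difference of two solutions, which satisfies a stochastic Volterra equation, as a population with immigration.

## 1. Introduction

Let $S$ be $\mathbb R$ or $\mathbb T=\mathbb R/\mathbb Z$, and let $u_0$ be deterministic, bounded and continuous. We study

$$\partial_tu=\tfrac12\partial_x^2u+b(u)+\sigma(u)\dot W,\qquad u(0,\cdot)=u_0,\tag{1}$$

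where $\dot W$ is space-time white noise. Let $p_t$ and $P_t$ be the heat kernel and semigroup. Write $p\star f$ for space-time convolution and $p\star(f\dot W)$ for the corresponding Walsh integral. The norm and inner product of $L^2(S)$ are $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$. Put $\chi=1/\cosh$ on $\mathbb R$ and $\chi=1$ on $\mathbb T$.

A *solution* is a continuous adapted field, on a filtered space carrying an $(\mathcal F_t)$-white noise, such that

$$u=P_tu_0+p\star b(u)+p\star(\sigma(u)\dot W),\qquad\sup_{t\le T}E\|\chi u_t\|^2<\infty\ \text{ for all }T.$$

For coefficients of linear growth this class contains the usual $C_{\rm tem}$-valued solutions. A solution is *strong* if it is adapted to the filtration of $W$.

### Previous results

For one-dimensional SDEs, Yamada and Watanabe [YW] proved pathwise uniqueness when the modulus of $\sigma$ satisfies $\int_0\omega^{-2}=\infty$. Barlow [Ba] showed that it can fail below Hölder exponent $1/2$ even if $\sigma$ is bounded away from zero. For (1), the best known results are the following.

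* Mytnik and Perkins [MP] proved pathwise uniqueness for Hölder exponents $\gamma>3/4$. Li, Xiong and Yang [LXY] recently reached $\gamma=3/4$.
* Mueller, Mytnik and Perkins [MMP] proved nonuniqueness for $\sigma(u)=|u|^\gamma$, $\gamma<3/4$, $u_0=0$. Nonuniqueness among nonnegative solutions is proved in [BMP, Ch, SBM], and for the rough Heston equation in [Hu, Ne]. All these examples use a zero of $\sigma$.
* Han [Han] proved uniqueness *in law* on $\mathbb T$ for nondegenerate $\sigma$ of any positive Hölder exponent.

To our knowledge, two questions remained open. Does nondegeneracy also restore *pathwise* uniqueness below $3/4$? What is the exact analogue of the Yamada–Watanabe integral test? We answer both.

### New results

**Theorem 1.** *Let $\omega:[0,\infty)\to[0,\infty)$ be continuous, concave and nondecreasing, and vanish exactly at $0$. Put*

$$\mathcal I(\omega)=\int_0^1\frac{h^2}{\omega(h)^4}\,dh.$$

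*(i) If $\mathcal I(\omega)=\infty$, $b$ is Lipschitz and $|\sigma(x)-\sigma(y)|\le\omega(|x-y|)$, then pathwise uniqueness holds for (1).*

*(ii) If $\mathcal I(\omega)<\infty$, there is $\sigma:\mathbb R\to[1,2]$ with $|\sigma(x)-\sigma(y)|\le\omega(|x-y|)$ such that pathwise uniqueness fails for (1) with $b=0$, for every $u_0$. On $\mathbb T$ this equation has no strong solution.*

Part (ii) follows from a criterion for a given $\sigma$.

**Theorem 2.** *Let $b=0$. Let $\sigma$ be Hölder of order $\theta\in(1/2,1]$, with $0<\inf\sigma\le\sup\sigma<\infty$. Suppose there are $\Lambda\ge1$, $h_0\in(0,1]$ and a nondecreasing $\omega_*:(0,1]\to(0,\infty)$ with $\mathcal I(\omega_*)<\infty$ such that*

$$\frac1{\Lambda h}\int_y^{y+\Lambda h}|\sigma(z+h)-\sigma(z)|^2dz\ge\omega_*(h)^2\qquad(y\in\mathbb R,\ 0<h\le h_0).\tag{R}$$

*Then for every $u_0$ and $T>0$ there are solutions $u,v$, driven by the same noise, with $P(u_T\ne v_T)>0$. On $\mathbb T$ there is no strong solution.*

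For example, take $\sigma(z)=4+\sum_{j\ge0}2^{-\gamma j}\cos(2\pi2^jz)$ with $1/2<\gamma<1$, and $b=0$. By these theorems and Lemma 5, pathwise uniqueness holds if and only if $\gamma\ge3/4$. Theorem 1(ii) also gives a single nondegenerate counterexample that is Hölder of every order below $3/4$.

### Method and credit

Xu [Xu] represents a Crump–Mode–Jagers population with immigration by a stochastic Volterra equation, in which a kernel acts on the immigration and on a branching martingale. He then uses a resolvent to pass to an Itô equation. Our argument resembles this correspondence, taken in the opposite direction. The difference of two solutions satisfies a Volterra equation, which we read as a population with immigration.

For uniqueness, we write the difference as a small remainder plus the descendants of signed immigrants. A resolvent energy estimate bounds the total immigration.

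For nonuniqueness, we feed two solutions with interlaced immigration and decompose them into families. A box of size $\ell^2\times\ell$ receives mass $\ell^3$. Heuristically, to escape the box its family must reach the height $h$ with $\ell\,\omega(h)^2=h^2$, hence mass $h\ell$. This has probability about $\ell^2/h=h^3/\omega(h)^4$. The sum of these probabilities over dyadic scales is the integral test. There is no branching property here, and Proposition 7 replaces it.

Interlaced immigration comes from [MMP, Ch]. Truncating the difference quotient of $\sigma$ and using a linear $L^1$ bound is also the starting point of [LXY]. Averaging over scales in Section 3 is in the spirit of [YW] and of Le Gall's local time argument, and uses Oskolkov's discretization of a concave modulus. Freezing the coefficient follows [FP]. The barrier in Section 6 is of Keller–Osserman type, as used for superprocesses in [Is].

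## 2. A linear lemma

We use the following known comparison result. It is [LXY, Proposition 2.1] and its proof, which applies on $\mathbb T$ with the weight removed; see also [Sh].

**Lemma 3.** *Let $\alpha,f$ be predictable, with $\alpha$ bounded and $E\int_0^T\|\chi f_t\|^2dt<\infty$. The equation*

$$y=p\star f+p\star(\alpha y\dot W)$$

*has a unique solution with $\sup_{t\le T}E\|\chi y_t\|^2<\infty$. If $f\ge0$ then $y\ge0$. In general $E|y|\le p\star E|f|$.*

The last bound follows from positivity by splitting $f=f^+-f^-$. It does not depend on $\alpha$.

## 3. Uniqueness: proof of Theorem 1(i)

The function $A(h)=\omega(h)/h$ is nonincreasing. If it is bounded, $\sigma$ is Lipschitz and the result is classical. So assume $A(0+)=\infty$.

Let $u,v$ be solutions with the same noise. Put $w=u-v$ and $a=\sigma(u)-\sigma(v)$. Fix $T$, and fix $\varepsilon>0$ with $A:=A(\varepsilon)\ge1$. Constants $C$ in this section do not depend on $\varepsilon$. Write $[f]=E\int\chi^2|f|\,dx$. We use

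$$|\chi'|,|\chi''|\le\chi,\qquad\int\chi^2\le2,\qquad P_t\chi^2\le C\chi^2\quad(t\le T).$$

### Step 1: remainder and immigration

Write $a=\alpha w+g$, where

$$\alpha=\frac aw1_{\{|w|\ge\varepsilon\}},\qquad g=a1_{\{|w|<\varepsilon\}}.$$

Then $|\alpha|\le A$ and $|g|\le\omega(\varepsilon)$. Let $\lambda=36A^4$ and $\beta(z)=\operatorname{sgn}(z)(|z|-\varepsilon)_+$. By Picard iteration, the Lipschitz equation

$$z=-\lambda\,p\star\beta(z)+p\star((\alpha z+g)\dot W)$$

has a solution with bounded second moments on $[0,T]\times S$. The field $y=w-z$ satisfies

$$y=p\star\big(\lambda\beta(z)+b(u)-b(v)\big)+p\star(\alpha y\dot W).$$

Lemma 3 and $|z|\le\varepsilon+|\beta(z)|$ give

$$[w_t]\le2\varepsilon+[\beta(z_t)]+C\lambda\int_0^t[\beta(z_s)]\,ds+C\int_0^t[w_s]\,ds.$$

Integrating in $t$ and applying Gronwall's lemma, we get

$$\int_0^T[w_t]\,dt\le C\varepsilon+C\lambda\int_0^T[\beta(z_t)]\,dt.\tag{2}$$

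### Step 2: the resolvent energy

Let $R=2\lambda(2\lambda-\partial_x^2)^{-1}$. Then $0\le R\le1$ and $\partial_x^2R=-2\lambda(1-R)$. The kernel of $R$ at the origin is $R_0=\sqrt{\lambda/2}$ on $\mathbb R$, and $R_0=\sqrt{\lambda/2}\coth\sqrt{\lambda/2}$ on $\mathbb T$. In both cases $R_0\le2\sqrt\lambda=12A^2$.

Put $Z=\chi z$ and $B=\chi\beta(z)$. In the sense of distributions,

$$dZ=\big(\tfrac12Z''-(\chi'z)'+\tfrac12\chi''z-\lambda B\big)dt+\chi(\alpha z+g)\,dW.$$

Apply Itô's formula to $|\hat Z_t(\xi)|^2$ and take expectations. Multiply by $2\lambda/(2\lambda+\xi^2)$ and integrate over $\xi$ (sum, on $\mathbb T$). All terms are absolutely integrable because $\sup_tE\|Z_t\|^2<\infty$. We obtain $0\le E\langle Z_T,RZ_T\rangle=E\int_0^T\Xi_t\,dt$, where

$$\Xi=-2\lambda\mathcal E+2\langle\chi'z,(RZ)'\rangle+\langle\chi''z,RZ\rangle-2\lambda\langle B,RZ\rangle+R_0\|\chi(\alpha z+g)\|^2$$

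and $\mathcal E=\langle Z,(1-R)Z\rangle\ge0$.

Since $\|(RZ)'\|^2\le2\lambda\mathcal E$, the second and third terms together are at most

$$\lambda\mathcal E+3\|Z\|^2\le\lambda\mathcal E+6\|B\|^2+12\varepsilon^2.$$

For the fourth, use $2\langle B,(1-R)Z\rangle\le\|B\|^2+\mathcal E$ and $z\beta(z)=\beta(z)^2+\varepsilon|\beta(z)|$. They give

$$-2\lambda\langle B,RZ\rangle\le\lambda\mathcal E-\lambda\|B\|^2-2\lambda\varepsilon\int\chi^2|\beta(z)|.$$

For the fifth, define

$$\vartheta_\varepsilon(r)=\frac{\omega(r)}{\omega(\varepsilon)}\quad(r\le\varepsilon),\qquad\vartheta_\varepsilon(r)=\frac{A(r)}{A(\varepsilon)}\quad(r>\varepsilon).$$

Then $|\alpha z+g|\le A|\beta(z)|+\omega(\varepsilon)\vartheta_\varepsilon(|w|)$. So the fifth term is at most

$$24A^4\|B\|^2+24A^2\omega(\varepsilon)^2\|\chi\vartheta_\varepsilon(|w|)\|^2.$$

When we add these bounds, the terms in $\mathcal E$ cancel. The coefficient of $\|B\|^2$ is $6+24A^4-\lambda\le0$. Therefore

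$$\lambda\int_0^T[\beta(z_t)]\,dt\le6T\varepsilon+12\frac{\omega(\varepsilon)^4}{\varepsilon^3}c(\varepsilon),\qquad c(\varepsilon):=E\int_0^T\|\chi\vartheta_\varepsilon(|w_t|)\|^2dt.\tag{3}$$

### Step 3: choosing the scale

Choose $\varepsilon_0$ with $A(\varepsilon_0)\ge1$. Let $\varepsilon_{j+1}$ be the largest number such that

$$\omega(\varepsilon_{j+1})\le\tfrac12\omega(\varepsilon_j)\quad\text{and}\quad A(\varepsilon_{j+1})\ge2A(\varepsilon_j).$$

At least one of these is an equality, and $\varepsilon_{j+1}\le\varepsilon_j/4$. Summing two geometric series gives $\sum_j\vartheta_{\varepsilon_j}(r)^2\le8/3$ for all $r$. Hence $\sum_jc(\varepsilon_j)<\infty$.

Put $m_j=\varepsilon_j^3/\omega(\varepsilon_j)^4$. If the first equality holds, then $\int_{\varepsilon_{j+1}}^{\varepsilon_j}h^2\omega^{-4}dh\le16m_j$. If the second holds, this integral equals $\int_{\varepsilon_{j+1}}^{\varepsilon_j}h^{-2}A(h)^{-4}dh\le16m_{j+1}$.

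Thus $\mathcal I(\omega)=\infty$ implies $\sum m_j=\infty$, and so $\liminf_jc(\varepsilon_j)/m_j=0$. By (2) and (3), $\int_0^T[w_t]\,dt=0$. By continuity, $u=v$. ∎

## 4. Regular moduli and examples

**Lemma 4.** *Let $\omega_*$ be positive and nondecreasing on $(0,1]$, with $\mathcal I(\omega_*)<\infty$. There is a continuous function $0<\rho\le\omega_*$ with $\mathcal I(\rho)<\infty$ such that*

$$\frac{\rho(h)}{h^{5/8}}\text{ is nondecreasing},\qquad\frac{\rho(h)}{h^{7/8}}\text{ is nonincreasing},\qquad\frac{h^3}{\rho(h)^4}\ge\frac1{\log^2(e/h)}.\tag{4}$$

*Proof.* Put $m(r)=r^3\omega_*(r)^{-4}+\log^{-2}(e/r)$ and

$$\tilde m(h)=20\int_0^1\min(h/r,r/h)^{1/2}\,m(r)\frac{dr}r.$$

Since $m(r)\ge m(h)/8$ on $[h/2,h]$, we have $\tilde m\ge m$. By Fubini, $\int_0^1\tilde m(h)\,dh/h<\infty$. Also $h^{1/2}\tilde m(h)$ is nondecreasing and $h^{-1/2}\tilde m(h)$ is nonincreasing. Take $\rho(h)=h^{3/4}\tilde m(h)^{-1/4}$. ∎

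**Lemma 5.** *Let $\rho>0$ on $(0,1]$, with $\rho(h)/h^{1/2}$ nondecreasing and $\rho(h)/h^{7/8}$ nonincreasing. Then*

$$\mathcal W(z)=\sum_{i\ge0}\rho(2^{-i})\cos(2\pi2^iz)$$

*satisfies $|\mathcal W(z+h)-\mathcal W(z)|\le C\rho(h\wedge1)$ for $h>0$. It satisfies (R) with $\omega_*=\rho/3$, $h_0=1/2$ and some $\Lambda$.*

*Proof.* The increment of the $i$th term is at most $\rho(2^{-i})\min(2,2\pi2^ih)$. Two geometric series give the upper bound.

For (R), choose $j\ge0$ with $2^jh\in(1/4,1/2]$. Let $j_0$ be a large fixed integer, and consider any interval of length $2^{j_0-j}$. On it, the increments of the terms with $i\ge j-j_0$ are orthogonal. The one with $i=j$ has root mean square $\sqrt2\sin(\pi2^jh)\rho(2^{-j})\ge\rho(2^{-j})$.

The increments with $i<j-j_0$ sum to at most $C2^{-j_0/8}\rho(2^{-j})\le\rho(2^{-j})/2$ in absolute value. So the total increment has root mean square at least $\rho(h)/2$.

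Take $\Lambda=2^{j_0+2}$. Every interval of length $\Lambda h$ contains such an interval occupying at least half of it. This gives (R). ∎

**Theorem 2 implies Theorem 1(ii).** Apply Lemma 4 to $\omega$, and take $\sigma=\frac32+c\mathcal W$ with $c>0$ small. Then $1\le\sigma\le2$ and $\sigma$ has modulus $\omega$. It is $5/8$-Hölder and satisfies (R) with $\omega_*=c\rho/3$. ∎

The rest of the paper proves Theorem 2. By Lemma 4 we may assume that (R) holds with $\omega_*=\rho$, where $\rho$ satisfies (4). Set $\rho(0)=0$.

Let $\ell_k=2^{-k}$. By (4), $h^2/\rho(h)^2$ is continuous, strictly increasing, and tends to $0$ at $0$. For large $k$, define $h_k$ and $\mu_k$ by

$$\ell_k\,\rho(h_k)^2=h_k^2,\qquad\mu_k=\frac{\ell_k^2}{h_k}=\frac{h_k^3}{\rho(h_k)^4}.$$

Again by (4), $h_{k+1}\le h_k/2$ and $h_k\ge c\ell_k^4$. Since $\mu_k\le4\int_{h_k/2}^{h_k}h^2\rho^{-4}dh$, we get

$$\sum_k\mu_k<\infty,\qquad\mu_k\ge ck^{-2}.\tag{5}$$

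In particular, for large $k$,

$$\ell_k^2\le h_k\le Ck^2\ell_k^2,\qquad\rho(h_k)\ge\ell_k^{3/2}.\tag{6}$$

## 5. Families and their branching rate

Fix $T>0$. A *box of level $k$* is a set

$$Q=[i\ell_k^2,(i+1)\ell_k^2)\times[j\ell_k,(j+1)\ell_k)\subset[T/3,2T/3]\times[0,1/4],\qquad i,j\in\mathbb Z.$$

Two boxes of the same level are *separated* if their closures are disjoint. Let $\tilde Q=I\times D$ be $Q$ enlarged on each side by $\ell_k^2/3$ in time and $\ell_k/3$ in space. Separated boxes have disjoint enlargements.

Let $\sigma_n$ be a Lipschitz mollification of $\sigma$ with $\|\sigma_n-\sigma\|_\infty\le\ell_n^2$. For bounded deterministic $f_0$, let $u^{f_0}$ be the solution of

$$u^{f_0}=P_tu_0+p\star f_0+p\star(\sigma_n(u^{f_0})\dot W).$$

All these solutions use the same noise.

In Sections 5 and 6 we take $k\le n$ and write $\ell,h,\mu$ for $\ell_k,h_k,\mu_k$. **All constants, and the meaning of "large $k$", depend only on the data of Theorem 2.** They do not depend on $n$, the boxes or the drifts.

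A *family founded in $Q$* is a field

$$w=u^{f_0+f}-u^{f_0},\qquad|f_0|\le1,\quad0\le f\le1_Q,$$

with $f_0,f$ deterministic. It satisfies the Volterra equation with immigration

$$w=p\star f+p\star(a\dot W),\qquad a=\sigma_n(u^{f_0+f})-\sigma_n(u^{f_0}).\tag{7}$$

Since $|a|\le\operatorname{Lip}(\sigma_n)|w|$, Lemma 3 gives $w\ge0$. Also $Ew=p\star f$. As $f$ has compact support, Gronwall's lemma gives $\sup_{t\le T}E\|w_t\|^2<\infty$. We may therefore integrate (7) in space, and

$$M_t:=\frac1{h\ell}\Big(\int w_t\,dx+\int_t^T\!\!\int f\Big)=M_0+\frac1{h\ell}\int_0^t\!\!\int a\,dW$$

is a nonnegative continuous square-integrable martingale with $M_0\le\mu$. Let $\tau=T\wedge\inf\{t:M_t\ge1\}$. For large $k$,

$$E\int_0^\tau\!\!\int a^2\le(h\ell)^2.\tag{8}$$

The branching rate $a^2$ has no pointwise lower bound in terms of $w$. The next lemma gives one after averaging in space. Put $\psi(r)=\min(r^{7/4},r)$.

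**Lemma 6.** *There are $c,\delta>0$ and $C$ such that, for large $k$, every family founded in a level-$k$ box $Q$ admits a measurable random field $r\ge0$ on $\tilde Q$ with*

$$\ell^{-3}E\iint_{\tilde Q}1_{\{t\le\tau\}}\Big|\frac wh-r\Big|\,dx\,dt\le C\ell^\delta,\tag{9}$$

*and, for every $t\in I$ and every deterministic measurable $\Psi:D\to[0,1]$,*

$$E\Big(\ell^{-1}\int_D\Psi\Big[c\,\psi(r)-\frac{a^2}{\rho(h)^2}\Big]dx\Big)_+\le C\ell^\delta.\tag{10}$$

*Proof.* Choose $\kappa\in(0,1/2)$ with $(2-\kappa)\theta\ge1$. Put $H=\ell^{2-\kappa}$ and $s=H^4$, so that $H^\theta\le\ell$. Write $u=u^{f_0}$ and $v=u^{f_0+f}$. For $(t,x)\in\tilde Q$ define

$$U=E[u(t,x)\mid\mathcal F_{t-s}],\qquad\hat w=E[w(t,x)\mid\mathcal F_{t-s}],\qquad r=\frac{\hat w}h1_{\{\hat w\le H\}},$$

$$Z(x)=\int_{t-s}^t\!\int p_{t-t'}(x-y)\,W(dt',dy).$$

The Gaussian field $Z$ is independent of $\mathcal F_{t-s}$, and its variance is comparable to $H^2$. Write $|\cdot|_2$ for the $L^2(\Omega)$ norm.

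*Step 1: freezing the coefficient.* The coefficients are bounded, so standard heat kernel estimates give

$$|u(t',y)-u(t,x)|_2\le C(|t-t'|^{1/4}+|x-y|^{1/2})\qquad(t,t'\in[T/4,T]).$$

Also $|u(t,x)-U|_2\le CH$. Hence, for $t'\in[t-s,t]$,

$$E|\sigma_n(u(t',y))-\sigma(U)|^2\le C(H^{2\theta}+|x-y|^\theta).$$

The drift is deterministic, so $u(t,x)-U$ is the stochastic convolution over $[t-s,t]$. Itô's isometry yields

$$|u(t,x)-U-\sigma(U)Z(x)|_2\le CH^{1+\theta}.\tag{11}$$

The same holds for $v$, with $U+\hat w$ in place of $U$. On $\{\hat w\le H\}$ we have $|\sigma(U+\hat w)-\sigma(U)|\le CH^\theta$. Therefore

$$\big|\big(v(t,x)-U-\hat w-\sigma(U)Z(x)\big)1_{\{\hat w\le H\}}\big|_2\le CH^{1+\theta}.\tag{12}$$

*Step 2: proof of (9).* By (11) and (12), the event $\{\hat w\le H\}$ contributes at most $CH^{1+\theta}/h\le C\ell^{1-\kappa}$ to (9). On its complement $r=0$, and conditioning on $\mathcal F_{t-s}$ gives

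$$E[w1_{\{\hat w>H,\ t\le\tau\}}]\le H^{-1}E[\hat w^21_{\{t-s\le\tau\}}].$$

On $\{t-s\le\tau\}$,

$$\hat w=p\star f+\int_0^{t-s}\!\!\int p_{t-t'}(x-y)\,a(t',y)1_{\{t'\le\tau\}}W(dt',dy).$$

Now $p\star f\le\ell^2$, and $\int_{I\cap(t',T]}\|p_{t-t'}\|^2dt\le C\ell$ for every $t'$. By (8),

$$\iint_{\tilde Q}E[\hat w^21_{\{t-s\le\tau\}}]\le C\big(\ell^7+\ell(h\ell)^2\big)\le C\ell^3h^2.$$

So $\{\hat w>H\}$ contributes at most $Ch/H\le Ck^2\ell^\kappa$ to (9).

*Step 3: the conditional mean.* Put

$$a_*=\big[\sigma(U+\sigma(U)Z(x)+\hat w)-\sigma(U+\sigma(U)Z(x))\big]1_{\{\hat w\le H\}},\qquad Y=\frac{a_*^2}{\rho(h)^2}.$$

By (11), (12) and (6),

$$\frac{|a1_{\{\hat w\le H\}}-a_*|_2}{\rho(h)}\le C\frac{H^{\theta(1+\theta)}+\ell^2}{\ell^{3/2}}\le C\ell^{\theta-1/2}.\tag{13}$$

Given $\mathcal F_{t-s}$, the variable $\sigma(U)Z(x)$ has density at least $c'/H$ on $[0,\Lambda H]$. If $0<\hat w\le H$, this interval contains at least $H/(2\hat w)$ nonoverlapping intervals of length $\Lambda\hat w$. Apply (R) on their translates by $U$, and then use (4). For some $c>0$ we get

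$$E[Y\mid\mathcal F_{t-s}]\ge2c\,\frac{\rho(\hat w)^2}{\rho(h)^2}1_{\{\hat w\le H\}}\ge2c\,\psi(r).\tag{14}$$

*Step 4: the conditional variance.* We have $Y\le CH^{2\theta}\ell^{-3}\le C/\ell$. Given $\mathcal F_{t-s}$, $Y(x)$ is a function of $Z(x)$.

Gebelein's inequality [Ge] says that the correlation between functions of two jointly Gaussian variables is bounded, in absolute value, by that of the variables. The covariance of $Z(x)$ and $Z(x')$ is $\int_0^sp_{2t'}(x-x')dt'\ge0$, which has integral $s$ in $x'$. Their correlation thus has integral at most $CH^2$. Consequently

$$\operatorname{Var}\Big(\ell^{-1}\int_D\Psi Y\,dx\ \Big|\ \mathcal F_{t-s}\Big)\le C\ell^{-4}\cdot\ell H^2=C\ell^{1-2\kappa}.\tag{15}$$

Finally, $a^2\ge\frac12a_*^2-(a1_{\{\hat w\le H\}}-a_*)^2$. With (14) this gives

$$c\,\psi(r)-\frac{a^2}{\rho(h)^2}\le\tfrac12\big(E[Y\mid\mathcal F_{t-s}]-Y\big)+\frac{(a1_{\{\hat w\le H\}}-a_*)^2}{\rho(h)^2}.$$

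Now (10) follows from (13) and (15). ∎

## 6. Two separated families rarely both survive

**Proposition 7.** *For large $k$, let $w,w'$ be families founded in separated level-$k$ boxes $Q,Q'$. Their background drifts may differ. Then*

$$E\min\Big(\int w_T\,dx,\ \int w'_T\,dx\Big)\le C\ell_k^3\mu_k.$$

*Proof.* Rescale time by $\ell^{-2}$ and space by $\ell^{-1}$. Replace $w,a,f$ by $w/h$, $a/\rho(h)$, $\ell^2f/h$, and keep the same letters, including $T$ for the new horizon.

Since $\ell\rho(h)^2=h^2$, equation (7) keeps its form, with a standard white noise. Now $Q,Q'$ are unit squares and $0\le f\le\mu1_Q$. All normalizing factors disappear from the definition of $M$ and from the left sides of (9) and (10). We must prove

$$E(M_T\wedge M'_T)\le C\mu^2.\tag{16}$$

Primes on processes and events refer to the second family. Put $L=\partial_t+\frac12\partial_x^2$.

*Step 1: a cutoff and a barrier.* Fix a smooth $\phi$ with $0\le\phi\le1$, equal to $1$ near $\overline Q$ and compactly supported in the interior of $\tilde Q$. Let $\Gamma=\operatorname{supp}L\phi$. Fix a smooth $d$ with $0\le d\le1$, equal to $0$ on $\Gamma$, and equal to $1$ on $Q$ and outside $\tilde Q$. Use translates of the same functions for every box. Put

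$$\Phi=(d+\mu)^{-14}-(1+\mu)^{-14}.$$

Then $\Phi$ vanishes on $Q$ and outside $\tilde Q$. For large $k$,

$$0\le\Phi\le\mu^{-14},\qquad\Phi\ge\tfrac12\mu^{-14}\text{ on }\Gamma,\qquad|L\Phi|\le C(1+\Phi^{8/7})1_{\tilde Q}.\tag{17}$$

The last bound holds because $|L\Phi|\le C(d+\mu)^{-16}$.

Let $X_t=\mu+\langle w_t,\Phi_t\rangle$ and $q_t=\int\Phi^2a^2dx$. Since $\Phi f=0$,

$$dX_t=\langle w_t,L\Phi_t\rangle\,dt+\int\Phi a\,W(dt,dx),\qquad d\langle X\rangle_t=q_t\,dt.$$

We claim that, for $t\in I$,

$$|\langle w_t,L\Phi_t\rangle|\le C_1(M_t+q_t^{4/7}+q_t)+e_t,\qquad E\int_I1_{\{t\le\tau\}}e_t\,dt\le\mu^2,\tag{18}$$

for some $e_t\ge0$.

To see this, put $\tilde q_t=\int_D\Phi^2\psi(r)dx$. Where $r\le1$, we have $(r\Phi^{8/7})^{7/4}=\Phi^2\psi(r)$. Where $r>1$, we have $r\Phi^{8/7}\le r+\Phi^2\psi(r)$. By Hölder's inequality,

$$\int_Dr\Phi^{8/7}\le C\tilde q_t^{4/7}+\int_Dr+\tilde q_t.$$

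Let $\Delta_t=(c\tilde q_t-q_t)_+$, so that $\tilde q_t\le(q_t+\Delta_t)/c$. By (17), the first part of (18) holds with

$$e_t=C\Big(\mu^{-16}\int_D|w-r|\,dx+\Delta_t+\Delta_t^{4/7}\Big).$$

By (9), and (10) with $\Psi=\mu^{28}\Phi_t^2$, the expectation in (18) is at most $C\mu^{-28}\ell^{4\delta/7}$. By (5), this is at most $\mu^2$ for large $k$.

*Step 2: a concave function.* Let $V(x)=x-13C_1x^{5/4}$. Choose $x_0\in(0,1]$ so that $\frac12\le V'\le1$ on $[0,x_0]$. Then $x/2\le V(x)\le x$ there. Take $k$ so large that $\mu<\min(x_0,1/3)$. Define

$$\zeta=T\wedge\inf\{t:M_t\vee M'_t\ge1\ \text{ or }\ X_t\vee X'_t\ge x_0\}.$$

For $0<X\le1$ we have $q^{4/7}\le X+X^{-3/4}q$ and $q\le X^{-3/4}q$. Also $\frac12V''(X)\le-2C_1X^{-3/4}$. So the Itô correction absorbs the terms in $q$ in (18). On $[0,\zeta]$, the drift of $V(X)$ is therefore at most

$$1_I(t)\big[C_1M_t+2C_1V(X_t)+e_t\big].\tag{19}$$

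*Step 3: inner and outer mass.* Put $J_t=\int_0^t\langle w_s,L\phi_s\rangle ds$. By (17), for $t\le\zeta$ and large $k$,

$$|J_t|\le C\mu^{14}\sup_{s\le t}X_s\le\mu^2.$$

Testing (7) with $\phi$ and $1-\phi$, define the martingales

$$N_t=2\mu+\int_0^t\!\!\int\phi a\,dW=2\mu+\langle w_t,\phi_t\rangle-\int_0^t\!\!\int f-J_t,$$

$$O_t=\mu^2+\int_0^t\!\!\int(1-\phi)a\,dW=\mu^2+\langle w_t,1-\phi_t\rangle+J_t.$$

On $[0,\zeta]$ both are nonnegative. Since $N+O=M-M_0+2\mu+\mu^2$, we also have $M\le N+O$ and $N\le2$ there.

Because $\tilde Q\cap\tilde Q'=\emptyset$, the martingale $N'$ has zero covariation with both $N$ and $X$. Hence, for every $t$,

$$E[(N'M)_{t\wedge\zeta}]\le E[(N'N)_{t\wedge\zeta}]+2EO_{t\wedge\zeta}=6\mu^2.\tag{20}$$

Let $\gamma(t)=E[N'_{t\wedge\zeta}V(X_{t\wedge\zeta})]$, so that $\gamma(0)\le2\mu^2$. By the product rule, (18)–(20) and $\zeta\le\tau$,

$$\gamma(t)\le C\mu^2+2C_1\int_{I\cap[0,t]}\gamma(s)\,ds.$$

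The interval $I$ has length $5/3$, so Gronwall's lemma gives

$$E[N'_\zeta X_\zeta]\le C\mu^2.\tag{21}$$

*Step 4: conclusion.* Let $\mathsf E=\{M_\zeta=1\text{ or }X_\zeta=x_0\}$. By (20) and (21), $E[N'_\zeta1_{\mathsf E}]\le C\mu^2$. Symmetrically, $E[N_\zeta1_{\mathsf E'}]\le C\mu^2$.

Outside $\mathsf E\cup\mathsf E'$ we have $\zeta=T$. Since $\phi_T=0$, there $M_\zeta=O_\zeta-\mu^2-J_\zeta\le O_\zeta$. Thus in all cases

$$M_\zeta\wedge M'_\zeta\le O_\zeta+O'_\zeta+N'_\zeta1_{\mathsf E}+N_\zeta1_{\mathsf E'}.$$

The right side has expectation at most $C\mu^2$. Since $M\wedge M'$ is a supermartingale, (16) follows. ∎

## 7. Proof of Theorem 2

### Step 1: interlaced immigration

Fix a box $Q_*$ of a large level $k_0$, and let $n\ge k_0+2$. Among the level-$n$ boxes in $Q_*$, with time index $i$ and space index $j$, select two collections:

* $\mathcal C_+$: those with $i$ even and $j\equiv0\pmod4$;
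* $\mathcal C_-$: those with $i$ even and $j\equiv2\pmod4$.

Call the elements of $\mathcal C=\mathcal C_+\cup\mathcal C_-$ *cells*. Distinct cells are separated, and each collection has total area $|Q_*|/8$.

For $\mathcal A\subset\mathcal C$, let $1_{\mathcal A}$ be the indicator of the union of its cells. Let $u[\mathcal A]$ be the solution with coefficient $\sigma_n$ and drift $1_{\mathcal A}-1_{\mathcal C_-}$. Define

$$F(\mathcal A)=\int\big(u[\mathcal A]-u[\emptyset]\big)(T,x)\,dx,\qquad G(\mathcal A)=F(\mathcal A\cap\mathcal C_+)\wedge F(\mathcal A\cap\mathcal C_-).$$

Both are nonnegative and increasing in $\mathcal A$. Moreover $EF(\mathcal C_\pm)=|Q_*|/8$, and $G$ vanishes on the empty set and on singletons. We shall prove

$$EG(\mathcal C)\le C|Q_*|\sum_{k>k_0}\mu_k,\tag{22}$$

with $C$ independent of $n$ and $k_0$.

### Step 2: second differences

For disjoint $\mathcal A,\mathcal B$, write $\nabla_{\mathcal B}G(\mathcal A)=G(\mathcal A\cup\mathcal B)-G(\mathcal A)$, and likewise for $F$. Then

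$$0\le\nabla_{\mathcal B}G(\mathcal A)\le\nabla_{\mathcal B\cap\mathcal C_+}F(\mathcal A\cap\mathcal C_+)+\nabla_{\mathcal B\cap\mathcal C_-}F(\mathcal A\cap\mathcal C_-).$$

If the cells of $\mathcal B$ lie in a box $Q$, both terms on the right are final masses of families founded in $Q$.

Now let $\mathcal B,\mathcal B'$ be disjoint from $\mathcal A$ and lie in separated level-$k$ boxes $Q,Q'$. We have

$$\nabla_{\mathcal B}G(\mathcal A\cup\mathcal B')-\nabla_{\mathcal B}G(\mathcal A)=\nabla_{\mathcal B'}G(\mathcal A\cup\mathcal B)-\nabla_{\mathcal B'}G(\mathcal A).$$

The left side is bounded in absolute value by a sum of four final masses of families founded in $Q$. The right side is bounded by four such masses for $Q'$. For nonnegative numbers, $(\sum x_i)\wedge(\sum y_j)\le\sum_{i,j}x_i\wedge y_j$. So Proposition 7 gives

$$E\big|\nabla_{\mathcal B}G(\mathcal A\cup\mathcal B')-\nabla_{\mathcal B}G(\mathcal A)\big|\le C\ell_k^3\mu_k.\tag{23}$$

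### Step 3: telescoping over scales

Consider only boxes inside $Q_*$. Each has eight children. Order the boxes of each level so that children of earlier boxes come earlier. For a level-$k$ box $Q$, define three sets of cells:

* $\mathcal C_Q$: the cells in $Q$;
* $\mathcal A(Q)$: the cells in level-$k$ boxes $Q'<Q$ that are not separated from $Q$;
* $\hat{\mathcal A}(Q)$, for $k>k_0$: the cells in level-$k$ boxes $Q'<Q$ whose parent is not separated from the parent of $Q$.

Put

$$\Sigma_k=\sum_{Q\text{ of level }k}\nabla_{\mathcal C_Q}G(\mathcal A(Q)).$$

Then $\Sigma_{k_0}=G(\mathcal C)$. Also $\Sigma_n=0$, because distinct cells are separated and $G$ vanishes on singletons.

If $Q_1<\dots<Q_8$ are the children of $P$, then

$$\hat{\mathcal A}(Q_i)=\mathcal A(P)\cup\mathcal C_{Q_1}\cup\dots\cup\mathcal C_{Q_{i-1}}.$$

Telescoping over the children gives

$$\Sigma_{k-1}=\sum_{Q\text{ of level }k}\nabla_{\mathcal C_Q}G(\hat{\mathcal A}(Q)).$$

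The set $\hat{\mathcal A}(Q)$ is obtained from $\mathcal A(Q)$ by adding the cells of at most $72$ level-$k$ boxes, each separated from $Q$. Add these boxes one at a time and apply (23). There are $|Q_*|/\ell_k^3$ boxes $Q$, so

$$E|\Sigma_{k-1}-\Sigma_k|\le C|Q_*|\mu_k.$$

Summing over $k_0<k\le n$ proves (22).

### Step 4: passage to the limit

By (5), we can fix $k_0$ so that the right side of (22) is at most $|Q_*|/16$. Put $u^{(n)}=u[\mathcal C_-]$ and $v^{(n)}=u[\mathcal C_+]$. Since $|x-y|=x+y-2(x\wedge y)$,

$$\int E|u^{(n)}-v^{(n)}|(T,x)\,dx\ge E|F(\mathcal C_+)-F(\mathcal C_-)|\ge\frac{|Q_*|}8\tag{24}$$

for every $n\ge k_0+2$.

The drift of $u^{(n)}$ is zero. That of $v^{(n)}$ is $f_n=1_{\mathcal C_+}-1_{\mathcal C_-}$. Since $\mathcal C_-$ is the spatial translate of $\mathcal C_+$ by $2\ell_n$,

$$|p\star f_n(t,x)|\le\int_0^t\|p_s-p_s(\cdot-2\ell_n)\|_{L^1}ds\le C\sqrt t\,\ell_n\longrightarrow0.$$

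The coefficients are uniformly bounded. Hence $u^{(n)}-P_tu_0$ and $v^{(n)}-P_tu_0$ satisfy the usual moment and increment bounds of all orders, uniformly in $n$. Viewing $W$ as a Brownian sheet, the triples $(u^{(n)},v^{(n)},W)$ are tight for locally uniform convergence. Let $(u,v,W)$ be a subsequential limit in law.

Independence of future noise increments from the past of the triple is preserved in the limit. So $W$ is a white noise for the joint filtration. By the increment bounds, the stochastic convolutions are approximated in $L^2$ by Riemann sums, uniformly in $n$. Since $\sigma_n\to\sigma$ uniformly, they pass to the limit. Thus $u$ and $v$ both solve (1) with $b=0$, with the same $u_0$ and the same noise.

By uniform integrability, $E|u^{(n)}-v^{(n)}|(T,x)\to E|u-v|(T,x)$ along the subsequence. By Lemma 3, these functions are dominated by the integrable function $(p\star1_{Q_*})(T,\cdot)$. Therefore (24) gives

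$$\int E|u-v|(T,x)\,dx\ge|Q_*|/8>0.$$

This proves pathwise nonuniqueness.

### Step 5: no strong solution on the torus

Han [Han, Theorem 1.1] proves the following, up to a linear time change. On $\mathbb T$, if $b=0$ and $\sigma$ is Hölder of some positive order, bounded, and bounded away from zero, then (1) has uniqueness in law for every deterministic $u_0\in L^2$.

The martingale measure $\sigma(u)W$ is determined by $u$. Integrating $1/\sigma(u)$ against it recovers $W$. Hence the joint law of $(u,W)$ is unique. If one solution were a measurable function of its noise, every solution would be the same function of its noise. This contradicts Step 4. ∎
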